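\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
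\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Nbar}{\overline{N}}

\title[Effective Cones of Moduli of Torsion Sheaves]{Effective Cones of the Moduli Spaces of Torsion Sheaves on Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the pseudoeffective cone of the moduli space of one-dimensional sheaves with integral support on a large class of rational surfaces, which includes the toric surfaces, the del Pezzo surfaces, and the blowups of $\bP^2$ at any number of very general points. If the polarization satisfies Walter's condition and the degree is large, then for every Euler characteristic this cone is the closed cone spanned by the Chern characters of slope-semistable vector bundles of the appropriate slope. It is spanned by theta divisors, and its facets are dual to free rational curves. It follows that the sharp Bogomolov inequality on these surfaces is rational and piecewise quadratic at each rational slope.
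\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be a smooth complex projective rational surface with canonical class $K$, and let $L$ be a line bundle on $S$. The line bundles of Euler characteristic $\chi$ on smooth curves in $|L|$ are parametrized by an open subset of Simpson's moduli space of torsion sheaves. We will study divisors on the larger open set $N=N(L,\chi)$ of sheaves with integral support. On $\bP^2$, and more generally on a del Pezzo surface with $L$ sufficiently ample, the complement of $N$ has codimension at least two, so $N$ has the same divisors as the projective moduli space.

The main source of effective divisors on $N$ is vector bundles. If $E$ is a bundle with $\Ext^*(E,\cF)=0$ for a general $\cF\in N$, then the sheaves for which this fails form a divisor, called a theta divisor. Such an $E$ is necessarily slope-semistable. One would like to know whether theta divisors span the effective cone, and which semistable bundles contribute to it.

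We will answer both questions in the following setting. The surface $S$ either has a reduced anticanonical curve with at worst nodes, or is a blowup of $\bP^2$ at very general points. The ample class $H$ satisfies the condition $(K+f)\cdot H<0$ of \cite{walter}, where $f$ is the fiber class of some ruling. Finally, $L=dH$ with $d$ large, and $\chi$ is arbitrary. We prove that \emph{the closure of the effective cone of $N$, the closed cone spanned by theta divisors, and the closed cone spanned by the $\mu_H$-semistable bundles of $H$-slope $\chi/d$ are all equal}. Away from one ray, this cone is locally rational polyhedral. It has finitely many facets up to twisting by line bundles, and each facet is dual to a free rational curve in $N$. These are theorems \ref{main} and \ref{general}.

Walter's condition holds for every polarization of a Hirzebruch surface, and for every polarization of a ruled del Pezzo surface of degree at least three, because there $-K-f$ is effective. On any ruled surface it holds once we add enough fibers to $H$. On a blowup of the plane, it holds for a class of degree $a$ and multiplicities $m_i$ whenever $\sum_{i\geq2}m_i<2a$. I do not know whether it can be weakened to $K\cdot H<0$, nor whether the effective cone is always closed.

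The starting point of this paper is \cite{woolf}, where Woolf finds the effective cone on $\bP^2$ for most numerical invariants by matching theta divisors with moving curves. The case $\chi=1$ is also treated in \cite{choichung}. Coskun, Huizenga, and Woolf then found the effective cone of every moduli space of sheaves on the plane \cite{chw}, and Li and Zhao \cite{lizhao} described the birational models, in the program begun in \cite{abch}. The last two results depend on the classification of exceptional bundles in \cite{dlp}. Ryan \cite{ryan} adapts the method to sheaves of positive rank on $\bP^1\times\bP^1$ and conjectures that it gives the whole cone there. On K3 surfaces the problem is solved in \cite{bayermacri}. To my knowledge, the plane has been the only rational surface on which the answer was known for all $\chi$ and all large degrees.

Exceptional bundles do not suffice in general. Even on Hirzebruch surfaces they fail to control the existence of semistable sheaves, and the sharp Bogomolov inequality is obtained in \cite{ch} as a limit. Our proof makes no use of them. In fact it runs the other way, and shows that the least discriminant of a semistable bundle of given slope, in the sense of an infimum, is a rational number (corollary \ref{bogomolov}).

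The divisors are constructed in section \ref{sec:eff}, where we prove a version of the criteria of Faltings \cite{faltings} and King \cite{king} for the existence of an orthogonal bundle. The argument with a general homomorphism there is adapted from work of Schofield \cite{schofield} and Crawley-Boevey \cite{cb} on quivers. Where the criterion stops applying, the general sheaf is an extension of two complexes, and as in \cite{abch} we vary the extension class in a pencil. The difficulty is that the members of this pencil need not be sheaves. In section \ref{sec:curves} we show that the pencil can be modified and deformed into $N$, by comparing the dimension of its deformation space with the canonical class of a compactification, which we compute in section \ref{sec:canonical}.

\section{Preliminaries on the Moduli Space}

Throughout, the general member of $|L|$ is a smooth connected curve of genus $g\geq1$, and $\kappa=-K\cdot L\geq2$. Thus $h^0(K+L)=g$ and $h^0(L)=g+\kappa$. We fix a ruling $\pi:S\to\bP^1$ with fiber class $f$, and set $n=L\cdot f$. Since $g\geq1$, we have $n\geq2$. The support of a one-dimensional sheaf always means its Fitting support.

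Let $N=N(L,\chi)$ be the moduli space of pure sheaves of Euler characteristic $\chi$ whose support is an integral member of $|L|$. These sheaves are stable for every polarization, and $\Ext^2(\cF,\cF)=\Hom(\cF,\cF\otimes K)^*=0$. So $N$ is smooth of dimension $L^2+1$. It is proper over the locus of integral curves, with integral fibers \cite{aik}, and it is irreducible.

Let $v\in K(S)$ be the class of these sheaves. By Riemann--Roch,
\begin{equation}\label{rr}
\chi(u,v)=\rk(u)\chi-c_1(u)\cdot L,\qquad \chi(u,v)-\chi(v,u)=\kappa\rk(u).
\end{equation}
Put $v^\perp=\{\xi\in K(S)_\R:\chi(\xi,v)=0\}$. A class of positive rank has slope $\nu=c_1/\rk$ and discriminant $\Delta=\nu^2/2-\ch_2/\rk$, and it lies in $v^\perp$ exactly when $\nu\cdot L=\chi$. Subtracting a positive multiple of the class $[\cO_x]$ of a point increases $\Delta$ and fixes $\nu$.

Given a family $\cX$ on $S\times T$, with projection $p$ to $T$, we have the line bundles $(\det Rp_*R\cH om(\xi,\cX))^{-1}$. They define a linear map $\lambda:v^\perp\to\Pic(N)_\R$ (see \cite[\S8.1]{hl}). The class $\cL_0=\lambda(-[\cO_x])$ is the pullback of $\cO(1)$ from $|L|$.

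\begin{defn}
A vector bundle $E$ is orthogonal to $\cF$ if $\Ext^i(E,\cF)=0$ for all $i$. A rational class $\xi\in v^\perp$ is a theta class if some positive multiple of $\xi$ is the class of a nonzero bundle orthogonal to some $\cF\in N$, and hence to the general one.
\end{defn}

If $\xi$ is a theta class, then a multiple of $\lambda(\xi)$ is the class of a theta divisor, so it is effective. By taking direct sums, positive rational combinations of theta classes are theta classes. A bundle which is orthogonal to a line bundle on a smooth curve $C$ is semistable on $C$, by Riemann--Roch. So a bundle which is orthogonal to the general $\cF$ is $\mu_L$-semistable.

\begin{defn}
We call $L$ sufficiently ample if it is $2$-very ample, and $C_1\cdot C_2\geq3$ whenever $C_1+C_2\in|L|$ with $C_1$ and $C_2$ effective and nonzero.
\end{defn}

If $H$ is ample, then $dH$ is sufficiently ample for all large $d$. Indeed, when $H\cdot C_1\leq H\cdot C_2$, the Hodge index theorem gives $C_1\cdot C_2=dH\cdot C_1-C_1^2\geq d/2$.

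If $L$ is sufficiently ample, the non-integral curves have codimension at least three in $|L|$. This is because the image of the differential of $|L_1|\times|L_2|\to|L|$ at $(C_1,C_2)$ consists of sections which vanish on $C_1\cap C_2$, and this scheme contains a subscheme of length three.

The next lemma is standard; for the plane, see \cite{lepotier}.

\begin{lem}\label{picard}
If $L$ is sufficiently ample, then $\lambda:v^\perp\to\Pic(N)_\R$ is an isomorphism. If $\lambda(\xi)$ is effective, then either $\rk\xi>0$ or $\lambda(\xi)\in\R_{\geq0}\cL_0$.
\end{lem}

\begin{proof}
Let $C$ be the generic curve in $|L|$, and $J$ the generic fiber of $N\to|L|$. The fibers are integral, so the kernel of $\Pic N\to\Pic J$ is $\Z\cL_0$. The universal curve is a projective bundle over $S$, and its fibers over $|L|$ are integral in codimension one, so $\Pic C=\Pic S$. By Lefschetz theory, the monodromy acts irreducibly on the complex $H^1$ of a smooth member, so the invariant part of the N\'eron--Severi group of $J$ has rank one. Thus $\Pic(N)_\Q$ is filtered with three quotients: $\Q\cL_0$, a subspace of $L^\perp\subset\Pic(S)_\Q$, and a subspace of the line spanned by the principal polarization.

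On $J$, the class $\lambda(\xi)$ is numerically $\rk\xi$ times the principal polarization. If $\rk\xi=0$, it is the point of $\Pic^0(J)$ given up to sign by $c_1(\xi)|_C$. So $\lambda$ is an isomorphism. An effective divisor with $\rk\xi\leq0$ is disjoint from $J$, so it is pulled back from $|L|$.
\end{proof}

\section{The Canonical Class}\label{sec:canonical}

In this section and in most of section \ref{sec:curves}, we make the following assumptions. They will be arranged in section \ref{sec:cone} by blowing up a point.
\begin{enumerate}
\item[(A)] There is a reduced curve $D\in|-K|$ with at worst nodes, and for each component $D_i$ of $D$, the restriction $H^0(L)\to H^0(L|_{D_i})$ has rank at least two.
\item[(B)] The non-integral curves have codimension at least two in $|L|$.
\item[(C)] The class $L$ is primitive, and $\kappa>n$.
\end{enumerate}

We will use a theorem of Yuan \cite[Corollary 1.3]{yuan}: if every component $C_i$ of a curve $C\in|L|$ has $K\cdot C_i\leq0$, then the stack of semistable sheaves with support $C$ has dimension at most $g-1$.

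\begin{prop}\label{canonical}
There is a smooth projective variety $\Nbar$ containing $N$ as a dense open set, such that the support map extends to $\Nbar$ and
\[ K_{\Nbar}=-\kappa\cL_0+R, \]
where $R$ is effective and its support is the union of all the divisors in $\Nbar\setminus N$.
\end{prop}

\begin{proof}
Twisting by a line bundle, we may assume $\chi\neq0$. Since $L$ is primitive, every semistable sheaf of class $v$ is stable for a general polarization. In the resulting projective moduli space, let $N^+$ be the union of $N$ with the locus of sheaves whose support contains no component of $D$. For a sheaf $\cF$ in this locus, the map $\cF(-D)\to\cF$ is injective and not surjective. Since $\cF$ is simple, it follows that $\Hom(\cF,\cF(-D))=0$. So $N^+$ is smooth of dimension $L^2+1=\dim|L|+g$. By Yuan's theorem and (B), $N^+\setminus N$ has codimension at least two. Let $\Nbar$ be a resolution of the closure of $N^+$ which is an isomorphism over $N^+$. Every prime divisor in $\Nbar\setminus N$ then lies over curves which contain some fixed component of $D$.

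Let $Y\to\Nbar$ be the $\C^*$-bundle obtained by choosing an equation $s\in H^0(L)$ for the support. Let $\eta_1,\dots,\eta_g$ be a basis of $H^0(K+L)$. The residues $\Res(\eta_i/s)$ form a basis of $H^0(\omega_C)$, so they trivialize the relative cotangent bundle of $Y\to H^0(L)$ along the locus of line bundles on integral curves. If $ds$ is a constant volume form on $H^0(L)$, then
\[ \Omega=ds\wedge\Res(\eta_1/s)\wedge\dots\wedge\Res(\eta_g/s) \]
is a nowhere vanishing top form on this locus, whose complement in $N$ has codimension at least two. The form $\Omega$ has weight $\kappa$ for $\C^*$. So it is a rational section of $K_{\Nbar}+\kappa\cL_0$, and its divisor $R$ is supported off $N$. It remains to show that $\Omega$ vanishes along every prime divisor $Z\subset Y$ on which $s|_{D_i}=0$ for some $i$.

For this we separate variables, as in the theory of integrable systems on Poisson surfaces \cite{hurtubise}. Let $\sigma$ be an equation of $D$, and choose coordinates
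\[ s=\sigma\sum_{i=1}^g a_i\eta_i+\sum_{j=1}^\kappa b_js_j \]
on $H^0(L)$. By (A), we can arrange that $b_1$ and $b_2$ vanish on $Z$. Over a finite extension of $\C(|L|)$, a translation identifies the generic fiber of $N$ with $\Pic^g(C)$, and this does not affect $\Omega$. So on a normal finite cover $Y'\to Y$, the generic sheaf is represented by a divisor $x_1+\dots+x_g$, where the $x_j:Y'\dashrightarrow S$ are dominant rational maps. By the formula for the differential of the Abel--Jacobi map, $\Omega$ is the iterated residue of
\[ \frac{ds\wedge\det(\eta_i(x_j))}{s(x_1)\cdots s(x_g)} \]
along $s(x_1)=\dots=s(x_g)=0$ in $H^0(L)\times S^g$. We can solve these equations for the $a_i$. The Jacobian is $\det(\eta_i(x_j))\prod_j\sigma(x_j)$, and so
\[ \Omega=\pm\, db_1\wedge\dots\wedge db_\kappa\wedge x_1^*(\sigma^{-1})\wedge\dots\wedge x_g^*(\sigma^{-1}). \]

Let $Z'\subset Y'$ be a prime divisor over $Z$, with ramification index $e$. Since $D$ is nodal, $\sigma^{-1}$ is a logarithmic $2$-form, and so its pullbacks are logarithmic along $Z'$. The same is true of $db_1/b_1$ and $db_2/b_2$. Hence $\Omega/(b_1b_2)$ has at most a simple pole along $Z'$, and
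\[ e(\operatorname{ord}_Z\Omega+1)=\operatorname{ord}_{Z'}\Omega+1\geq\operatorname{ord}_{Z'}(b_1b_2)\geq2e. \qedhere \]
\end{proof}

\section{Effective Divisors}\label{sec:eff}

In this section we construct orthogonal bundles. We do not need (A), (B), or (C), and $\cF\in N$ can be any sheaf with smooth support.

Let $\cQ$ be the category of sheaves on $S$ which are globally generated on the generic fiber of $\pi$. Let $\cR$ be the category of torsion-free sheaves with no sections on the generic fiber. These form a torsion pair, so
\[ \cA=\{X\in D^b(S):\cH^{-1}(X)\in\cR,\ \cH^0(X)\in\cQ,\ \cH^i(X)=0\text{ otherwise}\} \]
is the heart of a bounded t-structure. From now on, subobjects and quotients are taken in $\cA$. A subobject of $\cF$ is a sheaf $A\in\cQ$ with a map to $\cF$ whose kernel, as a map of sheaves, lies in $\cR$.

Since $K\cdot f=-2$, we have $\cR\otimes K\subset\cR$. Serre duality then gives
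\begin{equation}\label{ext3}
\Ext^i(X,X')=0\quad\text{for }X,X'\in\cA\text{ and }i\notin\{0,1,2\}.
\end{equation}
Define an additive function by $\ell(X)=2c_1(X)\cdot f+\rk X$. Splitting the cohomology sheaves on the generic fiber shows that
\begin{equation}\label{ell}
\ell(X)\geq|\rk X|\quad\text{for }X\in\cA,
\end{equation}
and that $\ell(X)=0$ only for sheaves supported in finitely many fibers. We have $\ell(v)=2n$. In particular, $\rk A$ and $c_1(A)\cdot f$ are bounded as $A$ ranges over the subobjects of $\cF$.

\begin{defn}
A vector bundle is balanced if its restriction to the generic fiber is a sum of copies of $\cO$ and $\cO(1)$. Let $\Sigma\subset K(S)_\R$ be the set of classes of rank one with $0<c_1\cdot f<1$. Let
\[ \Xi(\cF)=\{\xi\in\overline\Sigma\cap v^\perp:\chi(\xi,A)\leq0\text{ for all subobjects }A\subset\cF\}. \]
\end{defn}

If $E$ is balanced, then $E\in\cQ$ and $E\otimes K\in\cR$. So $\Ext^2(E,X)=0$ for all $X\in\cA$, and
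\begin{equation}\label{bounded}
\chi(E,A)\leq\hom(E,A)\leq\hom(E,\cF)\quad\text{for all }A\subset\cF.
\end{equation}
Fix a norm on $K(S)_\R$.

\begin{lem}\label{cone}
The set $\Sigma$ lies in the interior of the convex cone spanned by the balanced line bundles. For each $\xi\in\Sigma$, there are constants $c,\epsilon>0$ such that $\chi(\xi,A)\leq c-\epsilon\|A\|$ for all $A\subset\cF$.
\end{lem}

\begin{proof}
Suppose a linear function $\alpha\ch_2+\beta\cdot c_1+\gamma\rk$ is nonnegative on balanced line bundles. Evaluating on $\cO(y+kf)$ for all $k\in\Z$ gives $\alpha\,y\cdot f+\beta\cdot f=0$ both when $y\cdot f=0$ and when $y\cdot f=1$. So $\alpha=0$. Then $\beta$ is bounded below on the lattice $f^\perp$, so it is a multiple of $f$. The function is therefore a nonnegative combination of $c_1\cdot f$ and $\rk-c_1\cdot f$, and unless it is zero, it is positive on $\Sigma$. This proves the first statement.

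By \eqref{bounded}, $\chi(\xi',A)$ is now bounded above uniformly for $\xi'$ in a ball around $\xi$. The second statement follows because the Euler form is nondegenerate.
\end{proof}

\begin{lem}\label{polyhedral}
Over any bounded set of slopes, finitely many subobjects of positive rank suffice to define $\Xi(\cF)$. In particular, $\Xi(\cF)$ has the form $\Delta\geq\delta(\nu)$ for a continuous real-valued function $\delta$. If $\xi\in\Xi(\cF)$ and $\epsilon>0$, then $\chi(\xi-\epsilon[\cO_x],A)<0$ for every subobject $A\neq0,\cF$.
\end{lem}

\begin{proof}
A subobject $A\neq0,\cF$ of rank zero is a subsheaf of finite colength, so $\chi(\xi,A)<0$ for every $\xi\in v^\perp$ of rank one. Since $\chi(\cO_x,A)=\rk A$, the last statement follows.

A bounded set of slopes with $0\leq\nu\cdot f\leq1$ lies in the convex hull of the slopes of finitely many balanced line bundles $M_i$. For a class $\xi$ of rank one with such a slope, we can write $\xi=\sum t_i[M_i]+t[\cO_x]$ with $t_i\geq0$. Then
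\[ \chi(\xi,A)=\sum t_i\chi(M_i,A)+t\rk A. \]
There are finitely many possible ranks, and the integer vectors $(\chi(M_i,A))_i$ are bounded above by \eqref{bounded}. By Dickson's lemma, for each rank finitely many of these vectors dominate all the others.
\end{proof}

\begin{lem}\label{linear}
There is a constant $c$ such that $\hom(A,\cF/A)\leq c(1+\|A\|)$ for all $A\subset\cF$.
\end{lem}

\begin{proof}
The long exact sequence for $\Hom(A,\cdot)$ and Serre duality give
\[ \hom(A,\cF/A)\leq\hom(A,\cF)+\hom(A,A\otimes K)-\chi(A,A). \]
If $A$ has rank $r$, then $-\chi(A,A)=c_1(A)^2-2r\ch_2(A)-r^2$. The numbers $r$ and $c_1(A)\cdot f$ are bounded, and the intersection form is negative semidefinite on $f^\perp$. So this term has a linear upper bound.

Sheaves in $\cR$ have zero pushforward, so $\pi_*A\subset\pi_*\cF$. Thus $\pi_*A$ is a sum of at most $n$ line bundles, whose degrees are bounded above. Since $R^1\pi_*A$ is torsion, we have $\chi(\pi_*A)\geq\chi(A)$. The degrees are therefore at least $-k$, for some $k\geq0$ bounded linearly in $\|A\|$. We obtain a map $\cO(-kf)^n\to A$ which is surjective on the generic fiber. Neither $\cF$ nor $A$ has a nonzero subsheaf supported in a fiber, so
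\begin{align*}
\hom(A,\cF)&\leq n\,h^0(\cF(kf)),\\
\hom(A,A\otimes K)&\leq n\,h^0(A(K+kf))\leq n\,h^0(\cF(K+kf)).
\end{align*}
The last inequality holds because $\cR\otimes\cO(K+kf)\subset\cR$. Both bounds are linear in $k$.
\end{proof}

\begin{thm}\label{interpolation}
Let $\xi\in\Sigma\cap v^\perp$ be rational, and suppose that $\chi(\xi,A)<0$ for every subobject $A\neq0,\cF$. Then some multiple of $\xi$ is the class of a nonzero balanced bundle orthogonal to $\cF$.
\end{thm}

\begin{proof}
By lemmas \ref{cone} and \ref{linear}, for all large $m$ we have
\begin{equation}\label{largem}
\hom(A,\cF/A)+m\chi(\xi,A)\leq0\quad\text{for all }A\subset\cF.
\end{equation}
(The left side is zero for $A=0$ and $A=\cF$.) By lemma \ref{cone}, we can choose such an $m$ so that $m\xi$ is the class of a sum of balanced line bundles. This sum is unobstructed. So there is a family of balanced bundles $E$ of class $m\xi$ over a smooth variety which is versal at every point. Shrink the base so that $h=\hom(E,\cF)=\ext^1(E,\cF)$ is constant. We will show that $h=0$.

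The pairs $(E,\phi:E\to\cF)$ form a vector bundle $T$ over the base. By cohomology and base change, $T$ is versal for pairs, and each $\phi$ extends over every first-order deformation of $E$. The latter says that
\[ \phi_*:\Ext^1(E,E)\to\Ext^1(E,\cF) \]
is zero. The image of $\phi$ in $\cA$ is the quotient of $E$ by the largest subsheaf of $\ker\phi$ which lies in $\cQ$. Form this quotient at the generic point of $T$ and spread it out. After shrinking $T$, the images then form a flat family of quotient sheaves through which the maps $\phi$ factor.

Fix $(E,\phi)\in T$. Let $A$ be the image of $\phi$, and let $B=\cF/A$. Since $\Ext^2(E,\cdot)$ vanishes on $\cA$, the map $\Ext^1(E,E)\to\Ext^1(E,A)$ is surjective. It follows that $\Ext^1(E,A)\to\Ext^1(E,\cF)$ is zero, and so
\begin{equation}\label{h}
h=\ext^1(E,B)=\hom(E,B)+\chi(E,A).
\end{equation}

We claim that every $\psi:E\to B$ factors through $A$. Pulling back the extension $A\to\cF\to B$ along $\psi$ gives an element of $\Ext^1(E,A)$, which we lift to $\Ext^1(E,E)$. We obtain a self-extension $\tilde E$ of $E$, with a map $\tilde\phi:\tilde E\to\cF$ which restricts to $\phi$ on the subbundle and induces $\psi$ on the quotient. This is a first-order deformation of $(E,\phi)$, so it comes from a tangent vector to $T$. Hence $\tilde\phi$ factors through the corresponding self-extension $\tilde A$ of $A$, by a map which restricts to the inclusion on the subobject $A$. The composite $\tilde A\to\cF\to B$ descends to $\tilde A/A=A$, which proves the claim.

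Thus $\hom(E,B)=\hom(A,B)$, and \eqref{largem} and \eqref{h} give $h=0$.
\end{proof}

\section{Moving Curves}\label{sec:curves}

Recall that a map $u$ from $\bP^1$ to a smooth variety is free if the pullback of the tangent bundle is globally generated. A general deformation of a free curve passes through a general point, and avoids any given subset of codimension two \cite[II.3]{kollar}. So effective divisors are nonnegative on free curves. In this section we show that free curves account for all the inequalities of the previous section, and that semistable bundles satisfy these inequalities.

\begin{thm}\label{curves}
Assume (A), (B), and (C), and let $\cF\in N$ be very general. For each facet of $\Xi(\cF)$ which meets $\Sigma$, there is a free curve $u:\bP^1\to N$ such that $\cL_0\cdot u>0$ and $\lambda(\xi)\cdot u=0$ for all $\xi$ in the facet.
\end{thm}

Here very general means that $\cF$ has smooth support, and that it does not lie in the closure of the locus swept out by any non-dominant component of $\Hom(\bP^1,\Nbar)$.

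The facet is defined by $\chi(\cdot,A_0)=0$ for some $A_0\subset\cF$ of positive rank. Choose a very general point $\xi_0$ of the facet. Then the lattice
\[ \Lambda=\{w\in K(S):\chi(\xi_0,w)=0\} \]
has rank two, and it is spanned over $\Q$ by $v$ and $[A_0]$. Let $\cS$ consist of the objects of $\cA$ with class in $\Lambda$, all of whose subobjects $X'$ have $\chi(\xi_0,X')\leq0$. As usual, $\cS$ is closed under kernels, cokernels, and extensions, and it contains $A_0$ and $\cF$.

Since $v$ is primitive, the classes of rank zero in $\Lambda$ are the integer multiples of $v$. A nonzero sheaf supported in fibers does not have such a class. So $\ell\geq1$ on the nonzero objects of $\cS$, and $\cS$ has finite length. Moreover, if $X\in\cS$ has class $v$, then a proper nonzero subquotient of $X$ in $\cS$ has $0<\ell<2n$, and therefore \emph{has nonzero rank}. If $X$ is a sheaf, so are its subobjects, and the proper nonzero ones in $\cS$ then have positive rank.

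Let $A\subset\cF$ be a subobject in $\cS$ of the largest possible rank $r>0$, and let $B=\cF/A$.

\begin{lem}\label{notrigid}
There is a line in $\bP\Ext^1(B,A)$ through the class of $\cF$ whose general member is not isomorphic to $\cF$.
\end{lem}

\begin{proof}
First, $\Hom(A,B)=0$. If the image of a nonzero map had positive rank, its preimage in $\cF$ would have rank greater than $r$. If it had negative rank, the kernel would have rank greater than $r$. Next, by \eqref{ext3}, $\Ext^2(A,B)$ is a quotient of $\Ext^2(\cF,\cF)=0$. So $\chi(A,B)\leq0$, and \eqref{rr} gives
\[ \ext^1(B,A)\geq-\chi(B,A)=r\kappa-\chi(A,B)\geq r\kappa. \]
Since $\Hom(A,B)=0$, the extensions isomorphic to $\cF$ form one orbit of the group $(\Aut A\times\Aut B)/\C^*$. It is enough to show that $\hom(A,A)+\hom(B,B)\leq r\kappa$.

Suppose that $p$ of the Jordan--H\"older factors of $\cF$ in $\cS$ have positive rank and $q$ have negative rank, counted with multiplicity. Let $P$ be a factor. If $k=\hom(P,\cF)>0$, then $P^k\subset\cF$, so $0<k\rk P\leq r$. If $k=\hom(\cF,P)>0$, then $P^k$ is a quotient of $\cF$, so $0<-k\rk P\leq r$. Summing over the factors of $A$ and of $B$, we get
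\[ \hom(A,A)\leq\hom(A,\cF)\leq rp,\qquad\hom(B,B)\leq\hom(\cF,B)\leq rq. \]

The alternating form $\rk(w)\ell(w')-\rk(w')\ell(w)$ on $\Lambda$ takes values in $2n\Z$, because $v$ is part of a basis. If $w$ is the class of a factor of positive rank and $w'$ that of a factor of negative rank, its value is positive, and hence at least $2n$. Let $r_+$ be the sum of the positive ranks. The sum of the form over all $pq$ such pairs is $r_+\ell(v)=2nr_+$, so $pq\leq r_+$. By \eqref{ell}, $2r_+\leq2n$. Since $p,q\geq1$, we conclude from (C) that
\[ p+q\leq pq+1\leq n+1\leq\kappa. \qedhere \]
\end{proof}

\begin{defn}
A pencil is an object $\cX\in D^b(S\times\bP^1)$ whose general derived fiber $X_t$ belongs to $N$, and all of whose fibers have cohomology only in degrees $-1$ and $0$, with $\cH^{-1}(X_t)$ torsion-free. Its class is the element $\gamma\in K(S)$ such that
\[ [\cX]=v\boxtimes[\cO_{\bP^1}]+\gamma\boxtimes[\cO_t]. \]
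We write $\bar u:\bP^1\to\Nbar$ for the extension of the rational map which $\cX$ defines.
\end{defn}

The condition on the cohomology sheaves is open in families. Indeed, it says that the derived fibers of $X_t$ at points of $S$ lie in degrees $-2,-1,0$, and that degree $-2$ occurs at only finitely many points. If every $X_t$ lies in $N$, then $\lambda(\xi)\cdot\bar u=-\chi(\xi,\gamma)$.

\begin{lem}\label{degree}
For any pencil, $\cL_0\cdot\bar u\leq\rk\gamma$. If equality holds, every $X_t$ is a torsion sheaf.
\end{lem}

\begin{proof}
Only finitely many $X_t$ lie outside $N$. So for general $x\in S$, the restriction of $\cX$ to $\{x\}\times\bP^1$ is locally a two-term complex of bundles which is generically acyclic. It is therefore a torsion sheaf, of length $\rk\gamma$. The points with $X_t\in N$ contribute $\cL_0\cdot\bar u$ to this length. Any other point contributes positively unless $X_t$ vanishes at the generic point of $S$, and in that case $X_t$ is a torsion sheaf.
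\end{proof}

\begin{lem}\label{langton}
There is a pencil through $\cF$ whose fibers lie in $\cA$ and have only scalar endomorphisms, and whose class $\gamma$ lies in $\Lambda$ and has positive rank.
\end{lem}

\begin{proof}
The line of lemma \ref{notrigid} gives a triangle $A\boxtimes\cO(1)\to\cX\to B\boxtimes\cO$. This is a pencil of class $[A]$ with all its fibers in $\cS$. We now use Langton's method \cite{langton}, in the form given for complexes in \cite{ap}. Suppose that some fiber has a subobject $P\in\cS$ of negative rank, with quotient $Q$. Replace $\cX$ by the shifted cone $\cX'$ in the triangle
\[ \cX'\to\cX\to Q\boxtimes\cO_t. \]
The new fiber at $t$ is an extension of $P$ by $Q$, so it lies in $\cS$, and the other fibers are unchanged. The class becomes $\gamma-[Q]$, which has smaller rank. Since $\rk\gamma\geq0$ by lemma \ref{degree}, the process stops. Fibers which are sheaves are never modified.

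At the end, every proper nonzero subobject in $\cS$ of a fiber has positive rank, and every proper nonzero quotient has negative rank. So a nonzero endomorphism of a fiber is an isomorphism, and all endomorphisms are scalars. Finally, $\bar u$ is nonconstant and passes through $\cF$. The Jacobian containing $\cF$ has no rational curves, so $\rk\gamma\geq\cL_0\cdot\bar u>0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{curves}]
Let $\cX$ be the pencil of lemma \ref{langton}. By \eqref{ext3}, the cone of $\cO_{\bP^1}\to Rp_*R\cH om(\cX,\cX)$ is locally a complex of bundles in degrees $1$ and $2$. Its first cohomology sheaf $\cE$ is therefore a vector bundle, and its second is torsion. Hence $\cX$ is simple, $\Ext^1(\cX,\cX)=H^0(\cE)$, and $\Ext^i(\cX,\cX)=0$ for $i\notin\{0,1,2\}$.

Simple complexes without negative self-extensions form an algebraic space, with tangent space $\Ext^1$ and obstructions in $\Ext^2$ \cite{inaba,lieblich}. Let $T$ be an irreducible component of an \'etale neighborhood of $\cX$, passing through $\cX$. By \eqref{rr},
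\[ \dim T\geq1-\chi(\cX,\cX)=1-\chi(v,v)-\chi(v,\gamma)+\chi(\gamma,v)=\dim N+\kappa\rk\gamma. \]
After shrinking $T$, each of its points is a pencil of class $\gamma$ whose fibers are simple and have self-extensions only in degrees $0,1,2$. So the previous paragraph applies at each point of $T$.

On a dense open subset of $T$, the curves $\bar u$ define a morphism to a component $W$ of $\Hom(\bP^1,\Nbar)$. Its differential is injective, because a section of the bundle $\cE$ is determined by its restriction to an open set, where $\cE=\bar u^*T_N$. The closure of the locus swept out by $W$ contains $\cF$. So $W$ is dominant, and its general member is free. For a general point of $T$, proposition \ref{canonical} and lemma \ref{degree} give
\[ \dim T\leq\dim W=\dim N+\kappa\,\cL_0\cdot\bar u-R\cdot\bar u\leq\dim N+\kappa\rk\gamma. \]

Equality must hold throughout. Thus $T$ dominates $W$, and $R\cdot\bar u=0$. The general $\bar u$ is then free and misses every divisor in $\Nbar\setminus N$, so it lies in $N$. By lemma \ref{degree}, the fibers of the corresponding pencil are torsion sheaves. They are pure, since a subsheaf $\cO_x\subset X_t$ would give a non-scalar endomorphism $X_t\to\cO_x\to X_t$. By continuity their supports are those given by $\bar u$, which are integral. So every fiber lies in $N$, and $\lambda(\xi)\cdot\bar u=-\chi(\xi,\gamma)$. This vanishes on the facet because $\gamma\in\Lambda$, and $\cL_0\cdot\bar u=\rk\gamma>0$.
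\end{proof}

For the rest of the section we drop (A), (B), and (C), and assume that $L$ is very ample.

\begin{lem}\label{smoothing}
A semistable bundle of rank $k$ on a smooth curve $C\in|L|$ is a limit, as a sheaf on $S$, of line bundles on smooth curves in $|kL|$.
\end{lem}

\begin{proof}
The bundles $\cG$ on $C$ of given rank and degree with $\Hom(\cG,\cG\otimes K)=0$ form an irreducible family of smooth points of the stack of sheaves on $S$. So they all lie on the same component, and on no other. Since $\kappa\geq2$, they include the semistable bundles, and also the sums of line bundles whose degrees differ by at most one. Such a sum deforms to a sum of line bundles on $k$ general members of $|L|$. This is a limit of line bundles on the nodal union of these curves, and those deform along with the curve.
\end{proof}

\begin{prop}\label{semistable}
Let $E$ be a $\mu_L$-semistable bundle with $[E]\in v^\perp$. Then $\lambda(E)\cdot u\geq0$ for every free curve $u:\bP^1\to N$.
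\end{prop}

\begin{proof}
By the Mehta--Ramanathan theorem \cite[\S7.2]{hl}, $E$ is semistable on some smooth curve in $|jL|$, for $j$ large. By Faltings' theorem \cite{faltings}, there is a nonzero bundle $\cG$ on this curve with $H^*(E^*\otimes\cG)=0$. Then $\cG$ is semistable and has class $kv$ for some $k$. By lemma \ref{smoothing}, $E$ is orthogonal to the general member of $N(kL,k\chi)$.

Let $\cX$ be a family on $S\times\bP^1$ which induces $u$. Deforming $u$, we may assume that $X_0$ has smooth support. Since $u$ is free,
\[ \Ext^2(\cX^k,\cX^k\otimes p^*\cO(-1))=H^1(u^*T_N(-1))^{k^2}=0. \]
So every deformation of $X_0^k$ extends to a deformation of $\cX^k$. By lemma \ref{smoothing} again, $\cX^k$ deforms to a flat family of one-dimensional sheaves, one of which is orthogonal to $E$. The determinant line bundle of $E$ for this family has a nonzero section, and its degree is $k\lambda(E)\cdot u$.
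\end{proof}

\section{The Effective Cone}\label{sec:cone}

\begin{thm}\label{main}
Let $S$ be a smooth projective rational surface which has a reduced anticanonical curve with at worst nodes. Let $L$ be sufficiently ample of positive genus, with $(K+f)\cdot L\leq-2$ for the fiber class $f$ of some ruling. For any $\chi$, the following closed convex cones in $v^\perp\cong\Pic(N(L,\chi))_\R$ are equal:
\begin{enumerate}
\item the closure of the effective cone;
\item the closed cone spanned by the theta classes;
\item the closed cone spanned by the $\mu_L$-semistable bundles with $\nu\cdot L=\chi$.
\end{enumerate}
Every rational class in the interior is a theta class. Away from the ray of $\cL_0$, the cone is locally rational polyhedral. It has finitely many facets up to twisting by line bundles in $L^\perp$, and each facet is orthogonal to a free rational curve in $N$.
\end{thm}

If $H$ is ample and $(K+f)\cdot H<0$, then the hypotheses hold for $L=dH$ and all large $d$.

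\begin{proof}
Let $\cC$ be the closed convex set of classes $\xi\in v^\perp$ of rank one such that $\lambda(\xi)$ is nonnegative on all free curves in $N$. We will prove the following two statements.
\begin{enumerate}
\item[(i)] Over each bounded set of slopes, $\cC$ is defined by finitely many inequalities $\lambda(\xi)\cdot u\geq0$, with $u$ free and $\cL_0\cdot u>0$.
\item[(ii)] If $\xi\in\cC$ and $\epsilon>0$ are rational, then $\xi-\epsilon[\cO_x]$ is a theta class.
\end{enumerate}

We first prove them for a pair $(S,L)$ which satisfies (A), (B), and (C) in place of the hypotheses of the theorem. Let $\cF$ be very general. By lemma \ref{polyhedral} and theorem \ref{interpolation}, theta classes are dense in $\Xi(\cF)$, so $\Xi(\cF)\subset\cC$. Theorem \ref{curves} gives the opposite inclusion on $\overline\Sigma$. So $\cC\cap\overline\Sigma=\Xi(\cF)$. Twisting by multiples of a section of $\pi$ changes only $\chi$, and gives the same description on each slab $a\leq\nu\cdot f\leq a+1$ with $a\in\Z$. This proves (i), and it proves (ii) when $\nu\cdot f\notin\Z$.

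Suppose $\nu\cdot f\in\Z$. Choose $y\in L^\perp$ with $y\cdot f\neq0$, and rational classes $\xi_\pm\in\cC$ of slopes $\nu\pm y$. For small rational $t>0$, the two classes $(1-t)\xi+t\xi_\pm$ lie in $\cC$ and have non-integral degree on $f$. Their average is $\xi-ct[\cO_x]$ for a constant $c$. Subtracting $(\epsilon-ct)[\cO_x]$ from both gives two theta classes whose average is $\xi-\epsilon[\cO_x]$. This proves (ii).

Now let $(S,L)$ be as in the theorem. Let $b:S'\to S$ be the blowup of a smooth point $z$ of the anticanonical curve, let $\Gamma$ be the exceptional curve, and let $L'=b^*L-\Gamma$. The strict transform of the anticanonical curve is anticanonical, and (A) holds for $L'$ because $L$ is $2$-very ample. A non-integral member of $|L'|$ comes from a curve through $z$ which is non-integral or singular at $z$, so (B) holds. Since $L'\cdot\Gamma=1$ and $\kappa-1>n$, so does (C). Define $N'$ and $\cC'$ using $(S',L')$.

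Pushforward identifies $N'$ with an open subset of the divisor in $N$ of sheaves whose support contains $z$. It pulls $\lambda(\xi)$ back to $\lambda(b^*\xi)$. The normal bundle is $\cL_0$, so free curves in $N'$ are free in $N$. Hence $\cC\subset(b^*)^{-1}\cC'$.

Conversely, let $\xi\in(b^*)^{-1}\cC'$ and $\epsilon>0$ be rational. Some multiple of $b^*(\xi-\epsilon[\cO_x])$ is the class of a bundle $E'$ orthogonal to a general $\cF'\in N'$. This bundle is semistable on the general member of $|L'|$, and $(K_{S'}+\Gamma)\cdot L'=2-\kappa<0$. So
\[ \Ext^2(E',E'(-\Gamma))=\Hom(E',E'(K_{S'}+\Gamma))^*=0. \]
Every deformation of $E'|_\Gamma$ therefore extends to a deformation of $E'$. Since $E'$ has degree zero on $\Gamma$, we may assume that it is trivial there. Then $E'=b^*E$, and $E$ is orthogonal to $b_*\cF'$. So $\xi-\epsilon[\cO_x]$ is a theta class. Such classes are dense in $(b^*)^{-1}\cC'$, so $\cC=(b^*)^{-1}\cC'$, and (i) and (ii) hold for $(S,L)$.

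The cone (2) is contained in the cones (1) and (3). By lemma \ref{picard} and proposition \ref{semistable}, both of these are contained in the closed cone over $\cC$, which contains $\cL_0$ by (i). By (ii), that cone is contained in (2). So they are all equal. The lattice $L^\perp$ preserves the cone (3), and it acts cocompactly on the slopes with $\nu\cdot L=\chi$. By Bogomolov's inequality and the Hodge index theorem, the only classes of rank zero in (3) are the nonnegative multiples of $-[\cO_x]$. The remaining statements now follow from (i) and (ii).
\end{proof}

A blowup of the plane at ten or more very general points has no anticanonical curve, but we can reach it by deformation.

\begin{thm}\label{general}
Let $S$ be a blowup of $\bP^2$ at very general points, and let $H$ be an ample class with $(K+f)\cdot H<0$ for some ruling. Then the conclusions of theorem \ref{main} hold for $L=dH$, for all large $d$ and all $\chi$.
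\end{thm}

\begin{proof}
Specialize $S$ to the blowup $S_0$ at very general points of a smooth cubic, and let $D$ be the strict transform of the cubic. By adjunction, an integral curve of negative self-intersection other than $D$ is a $(-1)$-curve, or a $(-2)$-curve disjoint from $D$. The second case does not occur, because $\Pic S_0\to\Pic D$ is injective. The $(-1)$-curves deform to $S$, and both $H$ and $f$ are positive on $D$. By the Hodge index theorem and Nakai's criterion, $H$ is ample and $f$ is nef on $S_0$. A nef class with $f^2=0$ and $K\cdot f=-2$ defines a ruling. So for large $d$, theorem \ref{main} applies to $S_0$, lemma \ref{picard} applies to $S$, and the spaces $N$ form a smooth family with irreducible fibers near $S_0$.

An effective class on $N$ for the very general surface specializes to an effective class for $S_0$. By \cite{langton}, a semistable bundle on $S$ specializes to a $\mu_H$-semistable torsion-free sheaf on $S_0$. The class of this sheaf is that of its double dual minus a nonnegative multiple of $[\cO_x]$. So the cones (1) and (3) for $S$ are contained in the common cone for $S_0$.

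Conversely, a bundle $E$ which defines a theta divisor on $S_0$ is semistable, so $\Ext^2(E,E)=0$. It deforms to $S$ along with a sheaf orthogonal to it. So every theta class for $S_0$ is a theta class for $S$, and all the cones agree. Free curves also deform.
\end{proof}

\section{Sharp Bogomolov Inequalities}

The theorems above show that the pseudoeffective cone depends only on $H$ and the ratio $\chi/d$. They can also be read as statements about vector bundles. For $\nu\in\Pic(S)_\Q$, let $\delta_H(\nu)$ be the infimum of the discriminants of the $\mu_H$-semistable bundles of slope $\nu$, of any rank.

\begin{cor}\label{bogomolov}
Let $S$ be as in theorem \ref{main} or theorem \ref{general}, and let $H$ be an ample class with $(K+f)\cdot H<0$. Then $\delta_H(\nu)$ is rational for every $\nu$. For each $\mu\in\Q$, there are finitely many rational affine functions $l_1,\dots,l_k$ such that on the hyperplane $\nu\cdot H=\mu$ we have
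\[ \delta_H(\nu)=\max_{i,\;y}\left(\tfrac12(\nu+y)^2+l_i(\nu+y)\right), \]
where $y$ runs over the lattice $H^\perp\subset\Pic S$. On a bounded set of slopes, finitely many terms suffice.
\end{cor}

\begin{proof}
Choose $d$ large with $\chi=d\mu\in\Z$. A semistable class of slope $\nu$ lies in the common cone. A rational class in the interior of that cone is a theta class, so a multiple of it is semistable. Hence the part of the cone of rank one is given at rational slopes by $\Delta\geq\delta_H(\nu)$. Each facet has an equation $\Delta=\nu^2/2+l(\nu)$ with $l$ rational and affine. The facets are locally finite, and there are finitely many of them up to twisting by $H^\perp$.
\end{proof}

\end{document}
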